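\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\JJ}{\mathscr{J}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\XX}{\mathscr{X}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Ph}{\vec{\Phi}}
\newcommand{\Ps}{\vec{\Psi}}
\newcommand{\n}{\vec{n}}
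\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\mathrm{Ind}_{\W}}
\newcommand{\dm}{d\mathfrak{m}}
\newcommand{\dv}{d\mathrm{vol}}

\begin{document}

\title{Superlinear Growth of the Morse Index of Willmore Surfaces in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Morse index of a Willmore sphere in $S^3$ is bounded linearly by its energy, and that of a closed minimal surface is bounded linearly by its area and genus. We prove that no such bound holds for closed Willmore surfaces in general. For every large even $g$ we construct a closed immersed Willmore surface in $S^3$ of genus $g$, with energy at most $30g$ and Morse index at least $c\,g^{3/2}$. The surfaces are obtained by gluing triple covers of the Clifford torus along two kinds of necks, whose dilation fluxes have opposite signs and can be balanced against each other.
\end{abstract}

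\tableofcontents

\section{Introduction}

\subsection{Definitions and statement of main results}

For many variational problems on surfaces, the Morse index of a critical point is at most linear in its energy and its genus. This paper shows that the Willmore problem is an exception.

Let $\Sigma$ be a closed orientable surface of genus $g$, and let $\Ph:\Sigma\to S^3$ be a smooth immersion with mean curvature $H$ and trace-free second fundamental form $\I^\circ$. Its Willmore energy is
\begin{equation}\label{defW}
\W(\Ph)=\int_\Sigma(1+H^2)\,\dv=\frac12E(\Ph)+4\pi(1-g),\qquad\text{where}\quad E(\Ph)=\int_\Sigma|\I^\circ|^2\,\dv .
\end{equation}
The integrand of $E$ is unchanged by conformal changes of the ambient metric. The critical points of $\W$ are called Willmore immersions. No branch points are allowed in this paper.

\begin{definition}
The index $\Ind(\Ph)$ of a Willmore immersion is the largest dimension of a space of normal variations on which $D^2\W(\Ph)$ is negative definite.
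\end{definition}

Using Bryant's classification \cite{bryant}, Michelat \cite{mic1} proved that $\Ind\le\W/4\pi$ for Willmore spheres. His bound holds in any genus for inversions of complete minimal surfaces with embedded planar ends. It was refined in \cite{mic2,hmb}, and Hirsch, Kusner and M\"ader-Baumdicker \cite{hkm} showed that a non-round Willmore sphere has index exactly $\W/4\pi-3$. The other classical Willmore surfaces are the minimal surfaces of $S^3$. By Weiner's formula \cite{weiner} their Willmore index is at most their index for the area, which Ejiri and Micallef \cite{em} bounded linearly by area and genus. Both families therefore satisfy
\begin{equation}\label{linear}
\Ind(\Ph)\le C\big(\W(\Ph)+g\big)
\end{equation}
with a universal constant $C$. It is natural to ask whether \eqref{linear} holds for all closed Willmore surfaces. Our main result says that it fails by a power.

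\begin{theorem}\label{main}
There exist $c>0$ and $g_0$ with the following property. For every even $g\ge g_0$ there is a smooth Willmore immersion $\Ph_g$ of the closed connected orientable surface of genus $g$ into $S^3$ such that
\[
\W(\Ph_g)\le 30\,g\qquad\text{and}\qquad \Ind(\Ph_g)\ge c\,g^{3/2}.
\]
\end{theorem}

A Willmore surface of $S^3$ is also a Willmore surface of $S^n$, where its index is at least as large. So \eqref{linear} fails in every codimension.

The excess index comes from necks. We identify $S^3$ conformally with $\R^3\cup\{\infty\}$.

\begin{theorem}\label{necks}
There are constants $c,C>0$ such that each surface $\Ph_g$ contains at least $g/4$ disjoint annuli with the following properties.
\begin{itemize}
\item[\rm(i)] The Euclidean second fundamental form satisfies $|\Ph_g|\,|\I|\le Cg^{-1/2}$ on each annulus.
\item[\rm(ii)] Along each annulus the Gauss map stays within $Cg^{-1/2}$ of a great circle, and goes around it at least $c\sqrt g$ times.
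\item[\rm(iii)] Each annulus has energy $E\ge c$. Together they carry a definite fraction of the total energy.
\end{itemize}
\end{theorem}

Necks of this kind are known as the possible obstruction in the compactness theory. Laurain and Rivi\`ere \cite{lr} proved energy quantization for degenerating conformal classes under a smallness condition on the residues. Michelat and Rivi\`ere \cite{mr} proved upper semi-continuity of index plus nullity under a related condition. Li, Yin and Zhou \cite{lyz} showed that the Gauss map of a neck converges to a geodesic, and gave explicit non-closed examples. Martino \cite{martino} proved energy quantization under an index bound, by showing that long necks create negative directions. Thus neither the local model nor its instability is new. What is new here is that these necks occur on closed Willmore surfaces, and in such numbers that \eqref{linear} fails. We do not know whether $3/2$ is the largest possible exponent.

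\subsection{Organisation of the paper}

Section \ref{secneck} studies two kinds of necks in the cylinder $\R^3\setminus\{0\}\simeq\R\times S^2$. The first is a plane which rotates at a small rate $\eps$ as a function of $\log|X|$. If its length is $D$, it has energy about $2\pi\eps^2D$, while its index is at least a multiple of the total angle $\eps D$. When this angle is fixed, the energy decreases as the neck gets longer. So the neck pushes its two ends apart, with force $2\pi\eps^2$.

The second kind is the neck in the connected sum of Bauer and Kuwert \cite{bk}. If its length is $T$, it pulls its ends together with force $16\pi e^{-T}$. A chain of $N$ surfaces joined by such necks transmits this force over the length $D=NT$. It can therefore hold about $N$ rotating necks placed in parallel, provided that $N\eps^2\approx e^{-T}$. For fixed $T$ the energy and the genus are of order $N$, and the index is at least of order
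\[
N\cdot\eps D\approx Te^{-T/2}N^{3/2}.
\]

Two necks which run in parallel must leave the chain from a multiple point. For this reason the links of the chain are triple covers of the Clifford torus, which we study in Section \ref{sectorus}. Section \ref{secglue} carries out the gluing, with estimates independent of $N$. We first solve the equation modulo finitely many multipliers, and then remove these by balancing fluxes. This general scheme comes from the theory of constant mean curvature surfaces (see Kapouleas \cite{kap}, and Mazzeo and Pacard \cite{mp}). The two theorems are proved in Section \ref{secindex}.

\section{First and second variation on a neck}\label{secneck}

\subsection{Definitions and notations}

We write $X=(x,y,z)\in\R^3$. Let $\sigma_1,\sigma_2,\sigma_3$ be the reflections which change the sign of $x,y,z$ respectively, and let
\[
R_\varphi(x,y,z)=(x\cos\varphi-z\sin\varphi,\;y,\;x\sin\varphi+z\cos\varphi).
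\]
In this section we compute $E$ in the metric $|X|^{-2}|dX|^2$. This is the product metric of $\R\times S^2$, with $t=\log|X|$. Given functions $\varphi(t)$ and $v(t,\theta)$ with $|v|<\pi/2$, we define an immersed cylinder by
\begin{equation}\label{graph}
\Ph_{\varphi,v}(t,\theta)=e^tR_{\varphi(t)}(\cos v\cos\theta,\;\cos v\sin\theta,\;\sin v).
\end{equation}
Suppose that $\varphi$ is affine with slope $\eps$. By invariance under dilations and rotations,
\[
E(\Ph_{\varphi,v})=\int\Lambda(\eps,\theta,v,\nabla v,\nabla^2v)\,dt\,d\theta
\]
for a smooth function $\Lambda$ which does not depend on $t$. We denote by $\NN_\eps(v)$ the Euler--Lagrange expression of this integral with respect to $v$. It is a quasilinear elliptic operator of order four, and $\NN_\eps(v)=0$ if and only if $\Ph_{\varphi,v}$ is Willmore.

\subsection{The Willmore equation on a neck}

\begin{lemma}\label{lemeq}
\begin{itemize}
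\item[\rm(i)] For every $\eps$ we have $\NN_\eps(0)=0$.
\item[\rm(ii)] For $\eps=0$, the function $\Lambda$ agrees up to terms of order three with
\begin{equation}\label{quadratic}
\Lambda_2=\tfrac12(v_{tt}-v_{\theta\theta}-v)^2+2v_{t\theta}^2 .
\end{equation}
\item[\rm(iii)] Let $\LL=D\NN_0(0)$. If $\LL u=0$ on $\R\times S^1$ and $|u|\le Ce^{|t|/2}$, then
\[
u=(c_1+c_2t)\cos\theta+(c_3+c_4t)\sin\theta.
\]
In particular $u=0$ if $|u|\le Ce^{t/2}$, or if $|u|\le Ce^{-t/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $\varphi(t)=\eps t$. The isometry $(t,\omega)\mapsto(-t,\sigma_3\omega)$ of $\R\times S^2$ maps the surface $\Ph_{\varphi,v}$ to the surface $\Ph_{\varphi,\tilde v}$, where $\tilde v(t,\theta)=-v(-t,\theta)$. As $\NN_\eps(0)$ does not depend on $t$, it is equal to its opposite. This proves (i).

For $\eps=0$ the cylinder $v=0$ is totally geodesic. To first order in $v$ we have $\I_{tt}=v_{tt}$, $\I_{t\theta}=v_{t\theta}$ and $\I_{\theta\theta}=v_{\theta\theta}+v$, which gives (ii). Consequently
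\[
\LL=(\partial_t^2-\partial_\theta^2-1)^2+4\partial_t^2\partial_\theta^2=\big((\partial_t-1)^2+\partial_\theta^2\big)\big((\partial_t+1)^2+\partial_\theta^2\big).
\]
On the Fourier mode $e^{ik\theta}$ the characteristic roots are the integers $\pm1\pm k$. The root $0$ occurs only for $|k|=1$, where it is double. This proves (iii).
\end{proof}

\begin{lemma}\label{lemslow}
Let $Q(s)$ be a smooth curve in $SO(3)$, let $\n=Q(0,0,1)$, and let $\eps>0$. The cylinder $e^tQ(\eps t)(\cos\theta,\sin\theta,0)$ has energy
\[
E=\eps\int\Big(2\pi|\dot{\n}|^2+\eps\,G(\eps,Q,\dot Q,\ddot Q)\Big)ds,
\]
where $G$ is a universal smooth function.
\end{lemma}

\begin{proof}
Put $\omega=Q(\eps t)(\cos\theta,\sin\theta,0)$. The two fundamental forms are smooth functions of $\eps$, of $\theta$, and of $(Q,\dot Q,\ddot Q)$ evaluated at $s=\eps t$. The metric is $dt^2+d\theta^2+O(\eps)$, and the unit normal is $\n+O(\eps)$. The curves $t=\mathrm{const}$ are geodesics, so $\I_{\theta\theta}=0$. Moreover $\I_{tt}=O(\eps^2)$ and $\I_{t\theta}=-\eps\langle\dot{\n},\omega_\theta\rangle+O(\eps^2)$. Hence
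\[
|\I^\circ|^2\dv=\big(2\eps^2\langle\dot{\n},\omega_\theta\rangle^2+O(\eps^3)\big)\,dt\,d\theta,
\]
and it remains to integrate in $\theta$.
\end{proof}

\subsection{First variation under stretching}

Fix a smooth function $\chi$ which equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. For $\varphi$ affine of slope $\eps$, we define the \emph{flux} of $\Ph_{\varphi,v}$ at $t_*$ by
\begin{equation}\label{defflux}
F(\eps,v)=\frac{d}{d\tau}\Big|_{\tau=0}E\big(e^{\tau\chi(t-t_*)}\Ph_{\varphi,v}\big).
\end{equation}
Only the slab $|t-t_*|\le1$ contributes, and $F$ is a smooth function of $\eps$ and of $v\in C^2$ on this slab. In the next lemma, $\|\cdot\|$ is the $C^2$ norm on the slab.

\begin{lemma}\label{lemflux}
\begin{itemize}
\item[\rm(i)] For small $\eps$ and $v$, we have $F(\eps,v)=-2\pi\eps^2+O(|\eps|^3+\|v\|)$.
\item[\rm(ii)] Let $v_\rho=2\rho\cosh(t-t_*)\cos2\theta$. If $\rho>0$ is small and $\|v-v_\rho\|\le\rho$, then
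\[
F(0,v)=16\pi\rho^2+O\big(\rho\|v-v_\rho\|+\rho^3\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\ell(f,f',f'')$ be a Lagrangian in one variable, and define $f_\tau$ by $f_\tau(t+\tau\chi(t-t_*))=f(t)$. A change of variable and an integration by parts give
\begin{equation}\label{stretch}
\frac{d}{d\tau}\Big|_{\tau=0}\int\ell(f_\tau,f_\tau',f_\tau'')\,dt=\int\chi'(t-t_*)\Big(\ell-f'\ell_{f'}-f''\ell_{f''}+f'(\ell_{f''})'\Big)dt .
\end{equation}
The energy of $\Ph_{\varphi,0}$ has the form $\int\ell(\varphi',\varphi'')\,dt$, and $\ell(\eps,0)=2\pi\eps^2+O(|\eps|^3)$ by Lemma \ref{lemslow}. Formula \eqref{stretch} with $f=\varphi$ gives $F(\eps,0)=\ell(\eps,0)-\eps\,\partial_\eps\ell(\eps,0)$, and (i) follows.

Next, $F(0,v)=F_2(v)+O(\|v\|^3)$, where $F_2$ is the quadratic form obtained from $\Lambda_2$ in the same way. For $v=f(t)\cos2\theta$ we have
\[
\int_0^{2\pi}\Lambda_2\,d\theta=\frac\pi2(f''+3f)^2+8\pi f'^2 .
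\]
When $f''=f$, the bracket in \eqref{stretch} for this Lagrangian equals $4\pi(f^2-f'^2)$. Thus $F_2(v_\rho)=16\pi\rho^2$, which proves (ii).
\end{proof}

\subsection{Second variation along a rotating neck}

\begin{lemma}\label{leminstable}
There is $\eps_0>0$ with the following property. Let $\varphi$ be affine of slope $\eps\in(0,\eps_0]$, let $I=[t_0,t_0+4/\eps]$, and assume that $\|v\|_{C^2(I\times S^1)}\le\eps^3$. Then $\Ph_{\varphi,v}$ has a variation, compactly supported in the interior of $I\times S^1$, along which the second derivative of $E$ is negative.
\end{lemma}

\begin{proof}
Since $4>\pi$, we can fix $f\in C_c^\infty(0,4)$ with $\int(\dot f^2-f^2)\,ds<0$. Let $S_\psi$ be the rotation of angle $\psi$ about the $x$-axis. We vary \eqref{graph} by replacing $R_{\varphi(t)}$ with $R_{\varphi(t)}S_{\tau f(\eps(t-t_0))}$.

If $v=0$, Lemma \ref{lemslow} applies, with $|\dot{\n}|^2=\cos^2(\tau f)+\tau^2\dot f^2$. Therefore
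\[
\frac{d^2E}{d\tau^2}\Big|_{\tau=0}=4\pi\eps\int(\dot f^2-f^2)\,ds+O(\eps^2).
\]
In general the energy density is a smooth function of $\tau$ and of the $2$-jet of $v$, with bounds independent of $\eps$. So the presence of $v$ changes the second derivative by at most $C\|v\|_{C^2}|I|\le C\eps^2$.
\end{proof}

\section{Jacobi fields on a triple cover of the Clifford torus}\label{sectorus}

\subsection{Definitions and notations}

Let $\T=(\R/6\pi\Z)\times(\R/2\pi\Z)$, with coordinates $(a,b)$. We define $\Ps:\T\to\R^3\cup\{\infty\}$ by
\[
\Ps(a,b)=\frac{(\sqrt2\sin a,\;\sqrt2\sin b,\;\cos a-\cos b)}{2+\cos a+\cos b}.
\]
This is the stereographic image of a triple cover of the Clifford torus. The round metric of $S^3$ induces the metric $\frac12(da^2+db^2)$ on $\T$, and $E(\Ps)=12\pi^2$. By Weiner's formula \cite{weiner} (see also \cite[Section 2.3]{mic1}), the second variation of $E$ in a normal direction $f\n$ is $\int f\JJ f\,\dv$, where
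\[
\JJ=(\Delta+2)(\Delta+4),\qquad \Delta=2(\partial_a^2+\partial_b^2).
\]
For $j,l\in\Z$, the function $e^{i(ja/3+lb)}$ is an eigenfunction of $\JJ$ with eigenvalue
\begin{equation}\label{symbol}
4(\lambda_{j,l}-1)(\lambda_{j,l}-2),\qquad\text{where}\quad\lambda_{j,l}=\frac{j^2}9+l^2 .
\end{equation}

The preimages of $0$ and of $\infty$ are respectively
\[
q_k=(2\pi k,0)\qquad\text{and}\qquad p_k=(3\pi+2\pi k,\pi),\qquad k\in\{-1,0,1\}.
\]
The maps $a\mapsto-a$ and $b\mapsto-b$ cover $\sigma_1$ and $\sigma_2$. The first one sends $p_k,q_k$ to $p_{-k},q_{-k}$, and the second one fixes all six points. From now on, \emph{invariant} means invariant under the group generated by $\sigma_1$ and $\sigma_2$. By \eqref{symbol}, the invariant kernel of $\JJ$ is
\[
\KK=\mathrm{span}\{\cos a,\;\cos b,\;\cos a\cos b\}.
\]

The image of $\Ps$ has the equation $z(|X|^2-1)=x^2-y^2$. In the coordinates \eqref{graph} with $\varphi=0$, this reads
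\[
2\sinh t\,\sin v=\cos^2v\,\cos2\theta .
\]
For large $t$ the solution is $v=w(t,\theta)$, where
\begin{equation}\label{tail}
w(t,\theta)=e^{-t}\cos2\theta+O(e^{-3t}),
\end{equation}
and this expansion may be differentiated. We fix a large constant $L$. A punctured neighbourhood of $p_k$ is then parametrised by $\Ph_{0,w(t,\cdot)}$ for $t\ge L-1$, and a punctured neighbourhood of $q_k$ by $\sigma_3\Ph_{0,w(-t,\cdot)}$ for $t\le-L+1$.

Necks will be attached at a set of points $Z$, which is one of
\[
\{p_{-1},p_0,p_1\},\quad\{q_0,p_{-1},p_0,p_1\},\quad\{q_0,p_0\},\quad\{q_{-1},q_0,q_1,p_0\},\quad\{q_{-1},q_0,q_1\}.
\]
The \emph{ends} of $\T\setminus Z$ are the neighbourhoods $\{|t|\ge L\}$ of the points of $Z$, and the rest of $\T$ is the \emph{core}. The ends at $p_{\pm1}$ or $q_{\pm1}$ are called \emph{lateral}. For each of the five sets $Z$ we fix the following objects.

\medskip
\noindent\emph{A transversal deformation.} We choose a smooth equivariant map $\Gamma(P,u)\in S^3$, defined for $P\in\T\setminus Z$ and small $u\in\R$, such that $\Gamma(\cdot,0)=\Ps$ and $\partial_u\Gamma$ is transversal to the surface. Near the points of $Z$, for $|t|\ge L-1$, we require that $\Gamma$ be obtained by replacing $w$ with $w+u$ in the parametrisations above. On every end this moves the surface towards the side $z(|X|^2-1)>x^2-y^2$, so a partition of unity provides such a map.

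The \emph{transversal component} $Y^\pitchfork$ of a vector field $Y$ along the surface is the function for which $Y-Y^\pitchfork\partial_u\Gamma$ is tangent. Let $h>0$ be the normal component of $\partial_u\Gamma(\cdot,0)$ in the round metric. It is comparable to the distance $r$ to $Z$.

We also choose an invariant metric on $\T\setminus Z$ which equals $dt^2+d\theta^2$ on a neighbourhood of the ends, and denote its measure by $\dm$. Let $J$ be the linearisation at $u=0$ of the $L^2(\dm)$ gradient of $E(\Gamma(\cdot,u))$. As $\Ps$ is Willmore,
\begin{equation}\label{JJ}
(Ju)\,\dm=h\,\JJ(hu)\,\dv .
\end{equation}

\noindent\emph{The tilt function.} Fix a smooth function $\beta$ which vanishes on a neighbourhood of $(-\infty,L]$ and equals $1$ on $[L+1,\infty)$. If there are lateral ends, we deform the one at $p_{\pm1}$ or $q_{\pm1}$ by replacing $\varphi=0$ with $\varphi=\pm\alpha\beta(|t|)$. Let $\kappa$ be the transversal component of the derivative of this deformation at $\alpha=0$. The function $\kappa$ is invariant and is supported in the lateral ends, where $\kappa=\pm\cos\theta+O(e^{-|t|})$. We have $J\kappa=0$ for $|t|\ge L+1$, because the deformation is a rotation there. If there are no lateral ends, all terms containing $\alpha$ are omitted below.

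\medskip
\noindent\emph{The multipliers.} Let $\KK_Z$ be the space of functions in $\KK$ which vanish on $Z$. If $Z$ contains both $p_0$ and $q_0$, then $\KK_Z=\R(\cos a-\cos b)$. This line is spanned by the normal component of the dilation field $Y_1=X$.

If $Z=\{p_{-1},p_0,p_1\}$, then $\KK_Z$ has dimension two. It is spanned by the normal components of $Y_1$ and of the translation field $Y_2=\partial_z$. If $Z=\{q_{-1},q_0,q_1\}$, the same holds when $Y_2$ is the image of $\partial_z$ under the inversion $X\mapsto X/|X|^2$.

In each case we choose smooth invariant functions $\zeta_i$, compactly supported in $\{|t|<L\}$, such that
\begin{equation}\label{dual}
\int\zeta_i\,Y_{i'}^\pitchfork\,\dm=\delta_{ii'} .
\end{equation}

\subsection{Non-degeneracy}

\begin{lemma}\label{lemsum}
The following sum is negative:
\[
S=\sum_{j\ge1,\;3\nmid j}\;\sum_{l\in\Z}\frac1{(\lambda_{j,l}-1)(\lambda_{j,l}-2)} .
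\]
\end{lemma}

\begin{proof}
The two terms $(j,l)=(1,\pm1)$ add up to $-81/4$. The positive terms with $\lambda_{j,l}<3$ come from $(1,0)$, $(2,0)$, $(4,\pm1)$ and $(5,0)$. Their sum is $\frac{81}{136}+\frac{81}{70}+3\cdot\frac{81}{112}<4$.

If $\lambda=\lambda_{j,l}\ge3$, then $(\lambda-1)(\lambda-2)\ge\frac29\lambda^2$, and either $|l|\ge2$ or $j\ge5$. Comparison with integrals gives
\[
\sum_{|l|\ge2}\sum_{j\ge1}\lambda_{j,l}^{-2}\le\sum_{|l|\ge2}\frac{3\pi}{4|l|^3}<1,\qquad
\sum_{|l|\le1}\sum_{j\ge5}\lambda_{j,l}^{-2}\le3\int_4^\infty\frac{81}{s^4}\,ds=\frac{81}{64}.
\]
These terms therefore contribute less than $11$, and $S<-20+4+11<0$.
\end{proof}

\begin{prop}\label{nondeg}
Let $u$ be an invariant function on $\T\setminus Z$ with $|u|\le Ce^{-|t|/2}$ on the ends, and let $\alpha,\mu_i\in\R$. Assume that
\[
J(u+\alpha\kappa)=\sum_i\mu_i\zeta_i\qquad\text{and}\qquad\int u\,\zeta_i\,\dm=0\quad\text{for all }i.
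\]
Then $u=0$, $\alpha=0$ and $\mu=0$.
\end{prop}

\begin{proof}
Put $f=h(u+\alpha\kappa)$. Then $f=O(r)$, so $f$ is continuous on $\T$ and vanishes on $Z$. Near a point $P\in Z$, the distribution $\JJ f$ is supported at $P$. It annihilates every test function which is $O(r^2)$: after such a function is cut off at radius $\rho$, the pairing is $O(\rho)$. Thus $\JJ f$ is locally a combination of $\delta_P$ and its first derivatives. The fundamental solution of $\JJ$ has leading singularity $\mathrm{const}\cdot r^2\log r$. A derivative of $\delta_P$ would produce in $f$ a term of size $r|\log r|$, which is excluded. By \eqref{JJ} we get, on all of $\T$,
\[
(\JJ f)\,\dv=h^{-1}\sum_i\mu_i\zeta_i\,\dm+\nu,\qquad\text{where}\quad\nu=\sum_{P\in Z}c_P\,\delta_P .
\]

We test this equation with the functions $hY_i^\pitchfork\in\KK_Z$. By \eqref{dual} we get $\mu=0$. Testing with $\cos a$ and $\cos a\cos b$ then shows that $\nu$ has total mass zero on each of the fibres $\{p_k\}$ and $\{q_k\}$. As $\nu$ is invariant, either $\nu=0$, or
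\[
\nu=c\,(\delta_{p_1}+\delta_{p_{-1}}-2\delta_{p_0}),
\]
or $\nu$ is the same expression with $q$ in place of $p$. Up to normalisation, the Fourier coefficient of this measure at $(j,l)$ has modulus $3|c|$ if $3\nmid j$, and it vanishes if $3\mid j$. The Fourier series of $f$ converges absolutely by \eqref{symbol}. Therefore $\int f\,d\nu$ is a positive multiple of $c^2S$. But $f$ vanishes on $Z$, so $c=0$ by Lemma \ref{lemsum}.

It follows that $f\in\KK_Z$, so that $u+\alpha\kappa$ is a combination of the $Y_i^\pitchfork$. The function $\kappa$ vanishes on the support of $\zeta_i$, so \eqref{dual} shows that this combination is zero. Finally, $u$ decays on the lateral ends and $\kappa$ does not. Hence $\alpha=0$ and $u=0$.
\end{proof}

\section{Construction of the Willmore surfaces}\label{secglue}

\subsection{The approximate solution}

Let $T$ be large and let $g$ be an even integer. We put
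\[
K=\lfloor g/6\rfloor,\qquad N=g-2K,\qquad\text{and we assume that}\quad K\ge e^T .
\]
Then $N$ is even and $N\ge4K$. We also take parameters
\[
T_1,\dots,T_{N-1}\in[T,T+2],\qquad s_1=0,\qquad s_{n+1}=s_n+T_n .
\]
\emph{In this section, all constants are independent of $T$, of $g$ and of the $T_n$.}

For $1\le n\le N$, the $n$-th \emph{piece} is a copy of the core of $\T\setminus Z_n$. Here $Z_n$ contains $p_0$ if $n<N$, $q_0$ if $n>1$, $p_{\pm1}$ if $n\le K$, and $q_{\pm1}$ if $n>N-K$. We join the pieces by the following necks.
\begin{itemize}
\item For $1\le n<N$, a \emph{short neck} joins $p_0$ on piece $n$ to $q_0$ on piece $n+1$.
\item For $1\le j\le K$, two \emph{long necks} join $p_{\pm1}$ on piece $j$ to $q_{\pm1}$ on piece $N+1-j$.
\end{itemize}
A neck from piece $n$ to piece $n'>n$ is the cylinder $[s_n+L,s_{n'}-L]\times S^1$. Note that $n'-n$ is always odd. We put $D=s_{n'}-s_n$, we write $D_j$ for the value of $D$ on the $j$-th pair of long necks, and we let $t_*$ be the midpoint of the neck.

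The result is a closed connected surface $\Sigma$ on which $\sigma_1$ and $\sigma_2$ act. The reflection $\sigma_2$ acts on each neck by $\theta\mapsto-\theta$. The reflection $\sigma_1$ acts by $\theta\mapsto\pi-\theta$, and exchanges the two long necks of each pair. We extend the metrics and the measures $\dm$ of the pieces by $dt^2+d\theta^2$ and $dt\,d\theta$.

We aim for the rates of rotation
\[
\eps_1^*=e^{-T/2},\qquad\eps_j^*=e^{-T/2}K^{-1/2}\quad(2\le j\le K).
\]
The first pair rotates faster so that the whole chain is under tension. Let $\Theta_j$ be an element of $2\pi\Z$ closest to $\eps_j^*(N+1-2j)T$. As $N+1-2j\ge2K$, we have
\begin{equation}\label{sizes}
D_j\ge2KT,\qquad\Theta_j\ge Te^{-T/2}\sqrt K\ge T .
\end{equation}

The unknowns are an invariant function $u$ on $\Sigma$ and a number $\alpha_n\in[-1,1]$ for each of the $2K$ pieces with lateral ends. We set
\begin{equation}\label{rate}
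\eps_j=\frac{\Theta_j+\alpha_{N+1-j}-\alpha_j}{D_j}=\eps_j^*\big(1+O(1/T)\big).
\end{equation}
For small $u$ we define an immersion $\Ph[u,\alpha]:\Sigma\to S^3$ as follows. On piece $n$ it is $e^{s_n}\sigma_3^n\,\Gamma(\cdot,u)$. On a neck from $n$ to $n'$ it is $\sigma_3^n\Ph_{\varphi,v}$, where
\begin{equation}\label{defv}
v=\beta(s_{n'}-t)\,w^-+\beta(t-s_n)\,w^++u,\qquad w^-=w(t-s_n,\theta),\quad w^+=w(s_{n'}-t,\theta).
\end{equation}
On a short neck we take $\varphi=0$. On the long neck which leaves piece $n=j$ at $p_1$, we put $\psi(t)=\alpha_j+\eps_j(t-s_j)$ and
\[
\varphi(t)=\begin{cases}\beta(t-s_n)\,\psi(t)&\text{if }t\le t_*,\\ \Theta_j+\beta(s_{n'}-t)\,(\psi(t)-\Theta_j)&\text{if }t\ge t_* .\end{cases}
\]
On the other neck of the pair we take $-\varphi$.

These formulas fit together smoothly, because $n'-n$ is odd and $\Theta_j\in2\pi\Z$. The immersion is equivariant. Its derivative in $u$ is a global transversal vector field, so $\Sigma$ is orientable. The Euler characteristic of $\Sigma$ is $-2(N-1+2K)$, so its genus is $N+2K=g$.

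\subsection{Solution modulo multipliers}

Let $d=0$ on the pieces, and on a neck let $d$ be the distance to the boundary of the neck. For $k=0$ and $k=4$ we use the norms
\[
\|u\|_k=\sup_{P\in\Sigma}\;e^{d(P)/2}\,\|u\|_{C^{k,1/2}(B_1(P))} .
\]
Let $\zeta_{n,i}$ denote the functions $\zeta_i$ on piece $n$. There is one of them if $1<n<N$, and there are two if $n=1$ or $n=N$. Let $\XX$ be the space of triples $(u,\alpha,\mu)$, where $\alpha\in\R^{2K}$, $\mu=(\mu_{n,i})\in\R^{N+2}$, and $u\in C^{4,1/2}(\Sigma)$ is invariant and satisfies
\begin{align}
&\int u\,\zeta_{n,i}\,\dm=0&&\text{for all }n,i,\label{con1}\\
&\int_0^{2\pi}u(t_*,\theta)\cos\theta\,d\theta=\int_0^{2\pi}u_t(t_*,\theta)\cos\theta\,d\theta=0&&\text{on each long neck}.\label{con2}
\end{align}
The norm on $\XX$ is $\|u\|_4+\max|\alpha_n|+\max|\mu_{n,i}|$.

Let $\NN(u,\alpha)$ be the $L^2(\dm)$ gradient of $E(\Ph[u,\alpha])$ with respect to arbitrary variations of $u$, and put
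\[
\PP(u,\alpha,\mu)=\NN(u,\alpha)-\sum_{n,i}\mu_{n,i}\,\zeta_{n,i}.
\]
This is a smooth map from a ball of fixed radius in $\XX$ to the space of invariant functions with the norm $\|\cdot\|_0$.

\begin{lemma}\label{lemest}
We have $\|\PP(0)\|_0\le Ce^{-T/2}$, and $\|D^2\PP\|\le C$ on a ball of fixed radius. Moreover, the linearisation $D\PP(0)$ has the following two properties.
\begin{itemize}
\item[\rm(a)] On the set $\{d\ge1\}$,
\[
D\PP(0)(u,\alpha,\mu)=\LL u+\mathscr{R}u+O\big(e^{-d}\,T^{-1}\max|\alpha_n|\big),
\]
where $\mathscr R$ is an operator of order four whose coefficients are $O(e^{-d}+e^{-T/2})$.
\item[\rm(b)] Identify piece $n$, together with the adjacent half-necks, with a subset of $\T\setminus Z_n$. As $T\to\infty$, the coefficients of $D\PP(0)$ converge on compact sets, uniformly in $n$, to those of
\[
(u,\alpha,\mu)\mapsto J(u+\alpha_n\kappa)-\sum_i\mu_{n,i}\zeta_i .
\]
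\end{itemize}
\end{lemma}

\begin{proof}
On a piece, $\NN$ is one of five fixed operators. It does not depend on $\alpha$, it vanishes at $u=0$, and its linearisation is $J$.

On a collar $\{0\le d\le1\}$, $\NN$ is a fixed smooth function of the point and of the jets of three quantities. These are $u$, the term of \eqref{defv} which comes from the opposite end of the neck, and the difference between $\varphi$ and its value at the near end. It vanishes when all three vanish. The second quantity is $O(e^{-D})$. The third is affine in $\alpha$ with bounded coefficients, and is $O(e^{-T/2})$ for $\alpha=0$. This gives the two bounds on the collars.

Up to an error $O(1/D)$, the variation of $\varphi$ with $\alpha$ on a lateral collar of piece $n$ is $\pm\alpha_n\beta$. At a Willmore surface, the linearised Euler--Lagrange expression depends only on the transversal component of the variation, which here is $\alpha_n\kappa$. This gives (b) on the collars.

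On $\{d\ge1\}$ we have $\NN=\NN_\eps(w^-+w^++u)$, with $\eps=0$ or $\eps=\pm\eps_j$. We know that $\NN_0(w^\pm)=0$, and that $\NN_\eps(0)=0$ by Lemma \ref{lemeq}. Taylor's formula and \eqref{tail} give
\[
|\NN_\eps(w^-+w^+)|\le C\big(|\eps|e^{-d}+e^{-D}\big),
\]
and the same bound for derivatives. As $d\le D/2$, $D\ge T$ and $|\eps|\le Ce^{-T/2}$, the estimate for $\PP(0)$ follows.

The identity $\NN_\eps(0)=0$ also shows that the derivatives of $\NN_\eps(v)$ with respect to $\eps$ are bounded by the $4$-jet of $v$. This jet is $O(e^{-d/2})$ on the ball, and $O(e^{-d})$ for $u=0$. Every other term of $D^2\PP$ contains a variation of $u$ as a factor, and so decays like $e^{-d/2}$. Since $\eps$ is affine in $\alpha$ with coefficients $\pm1/D$, we obtain the bound on $D^2\PP$, property (a), and the rest of (b).
\end{proof}

\begin{prop}\label{proplin}
For large $T$, the operator $D\PP(0)$ is an isomorphism, and $\|D\PP(0)^{-1}\|\le C$.
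\end{prop}

\begin{proof}
The operator $D_u\NN(0,0)$ is elliptic and formally self-adjoint on a closed surface, and it commutes with the reflections. So it has Fredholm index zero on invariant functions. We have added $2K+N+2$ unknowns, and by invariance \eqref{con1} and \eqref{con2} amount to the same number of conditions. Hence $D\PP(0)$ has Fredholm index zero, and it is enough to prove that
\[
\|\xi\|_{\XX}\le C\|D\PP(0)\xi\|_0\qquad\text{for all }\xi\in\XX.
\]

Suppose that this fails. Then there is a sequence of configurations with $T\to\infty$, and of elements $\xi=(u,\alpha,\mu)$ of norm one, such that $\|D\PP(0)\xi\|_0\to0$.

Choose one piece $n$ in each configuration. Along a subsequence, $Z_n$ is constant, the numbers $\alpha_n$ and $\mu_{n,i}$ converge, and $u$ converges in $C^4_{\mathrm{loc}}(\T\setminus Z_n)$. By Lemma \ref{lemest}(b) and \eqref{con1}, the limit satisfies the hypotheses of Proposition \ref{nondeg}, so it is zero. The choice of the pieces was arbitrary. Therefore $\max|\alpha_n|+\max|\mu_{n,i}|\to0$, and $u\to0$ uniformly on $\{d\le d_0\}$ for every fixed $d_0$.

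The local Schauder estimates hold with uniform constants. Since $\xi$ has norm one, there are points $P$ at which $e^{d(P)/2}|u(P)|$ is bounded away from zero. By the previous paragraph, $d(P)\to\infty$. We translate $t$ so that $P$ lies at $t=0$. By Lemma \ref{lemest}(a), a subsequence of $e^{d(P)/2}u$ converges in $C^4_{\mathrm{loc}}(\R\times S^1)$ to a non-zero solution $u_\infty$ of $\LL u_\infty=0$.

If the distance from $P$ to the middle of its neck tends to infinity, then $|u_\infty|\le e^{t/2}$ or $|u_\infty|\le e^{-t/2}$. This contradicts Lemma \ref{lemeq}(iii).

Otherwise we may assume that this distance is bounded, and recentre at the middle of the neck. Then $|u_\infty|\le Ce^{|t|/2}$. By Lemma \ref{lemeq}(iii) and invariance under $\sigma_2$, we get $u_\infty=(c_1+c_2t)\cos\theta$. On a short neck, invariance under $\sigma_1$ forces $c_1=c_2=0$. On a long neck, \eqref{con2} does the same. This is again a contradiction.
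\end{proof}

By Lemma \ref{lemest} and Proposition \ref{proplin}, for large $T$ the map $\xi\mapsto\xi-D\PP(0)^{-1}\PP(\xi)$ is a contraction of a ball of small fixed radius in $\XX$. So there is a unique $\xi=(u,\alpha,\mu)$ in this ball with $\PP(\xi)=0$. It satisfies
\begin{equation}\label{solution}
\NN(u,\alpha)=\sum_{n,i}\mu_{n,i}\,\zeta_{n,i},\qquad\|\xi\|_{\XX}\le Ce^{-T/2}.
\end{equation}
By elliptic regularity, the immersion $\Ph=\Ph[u,\alpha]$ is smooth.

For fixed $T$ and $g$, this solution depends continuously on $(T_1,\dots,T_{N-1})$. To see this, identify the surfaces for nearby parameters by smooth changes of the variable $t$ which are translations near the ends and the middle of each neck. The space $\XX$ is then fixed, and $\PP$ depends smoothly on the parameters. As $D\PP(\xi)$ is invertible, continuity follows from the implicit function theorem and from uniqueness.

\subsection{Balancing of the fluxes}

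\begin{prop}\label{propbal}
For large $T$, there are $T_1,\dots,T_{N-1}\in[T,T+2]$ for which the solution \eqref{solution} has $\mu=0$. For these parameters, $\Ph$ is a Willmore immersion.
\end{prop}

\begin{proof}
\emph{Step 1: the fluxes.} We evaluate the flux \eqref{defflux} at the middle of each neck.

On the $n$-th short neck, \eqref{tail} and \eqref{solution} show that $v=v_\rho+O(e^{-3T/4})$ in $C^2$ on the slab $|t-t_*|\le1$, with $\rho=e^{-T_n/2}$. By Lemma \ref{lemflux}(ii), the flux is
\[
16\pi e^{-T_n}+O(e^{-5T/4}).
\]

On a long neck of the $j$-th pair, $v=O(e^{-D_j/4})=O(e^{-KT/2})$ on the slab, while $(\eps_j^*)^2\ge K^{-2}$. By Lemma \ref{lemflux}(i) and \eqref{rate}, the flux is
\[
-2\pi(\eps_j^*)^2\big(1+O(1/T)\big).
\]

For $1\le n<N$, let $B_n$ be the sum of the fluxes of all the necks which join a piece of index at most $n$ to a piece of index larger than $n$. These are the $n$-th short neck and the pairs of long necks with $j\le\min(n,N-n,K)$. Hence
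\[
e^TB_n=16\pi e^{T-T_n}-4\pi(1+\vartheta_n)+O(1/T),\qquad\vartheta_n=\frac{\min(n,N-n,K)-1}{K}\in[0,1].
\]
For large $T$ we get $B_n>0$ when $T_n=T$. Since $16e^{-2}<4$, we get $B_n<0$ when $T_n=T+2$. The $B_n$ are continuous on the cube $[T,T+2]^{N-1}$. By the Poincar\'e--Miranda form of Brouwer's theorem, they have a common zero. We fix such a choice of parameters.

\medskip
\emph{Step 2: the multipliers.} By \eqref{solution}, the first variation of $E$ in the direction of any vector field $Y$ along $\Ph$ is
\begin{equation}\label{firstvar}
DE(\Ph)[Y]=\sum_{n,i}\mu_{n,i}\int\zeta_{n,i}\,Y^\pitchfork\,\dm .
\end{equation}
Here the transversal component is taken along $\Ph$. On the support of $\zeta_{n,i}$, the immersion $\Ph$ is $O(e^{-T/2})$-close to $\Ps$ in $C^1$, after the similarity $e^{s_n}\sigma_3^n$ is undone. So \eqref{dual} holds along $\Ph$ up to an error $O(e^{-T/2})$.

Let $\chi_n$ be the function on $\Sigma$ which equals $\chi(t-t_*)$ on the necks counted in $B_n$, and is locally constant elsewhere. It equals $0$ on the pieces of index at most $n$, and $1$ on the others. Since the integrand of $E$ is invariant under dilations, $DE(\Ph)[\chi_nY_1]=B_n=0$. This derivative also vanishes for $\chi_0=1$ and for $\chi_N=0$.

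The function $\chi_{n-1}-\chi_n$ equals $1$ on piece $n$ and $0$ on all the other pieces. Formula \eqref{firstvar} with $Y=(\chi_{n-1}-\chi_n)Y_1$ therefore gives
\begin{equation}\label{mu1}
|\mu_{n,1}|\le Ce^{-T/2}\max_i|\mu_{n,i}|\qquad(1\le n\le N).
\end{equation}
For $1<n<N$ there is only one multiplier on piece $n$, so it vanishes. Four multipliers remain, on the pieces $1$ and $N$.

The field $\partial_z$ is conformal on $S^3$, so $DE(\Ph)[\partial_z]=0$. On piece $1$ it corresponds to $-Y_2$. On piece $N$, after rescaling, it has size $O(e^{-s_N})$. Thus \eqref{firstvar} gives
\[
|\mu_{1,2}|\le Ce^{-T/2}\max|\mu_{n,i}|.
\]
The conformal field which corresponds to $Y_2$ on piece $N$ has size $O(e^{-s_N})$ on piece $1$, and gives the same bound for $\mu_{N,2}$. Together with \eqref{mu1}, these bounds show that $\mu=0$ for large $T$. By \eqref{firstvar}, $\Ph$ is a critical point of $E$.
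\end{proof}

\section{Index estimate}\label{secindex}

We now fix $T$, large enough for Section \ref{secglue} and for the estimates below. For every even $g$ with $\lfloor g/6\rfloor\ge e^T$, let $\Ph_g$ be the Willmore immersion of genus $g$ given by Proposition \ref{propbal}.

\subsection{Proof of main theorem \ref{main}}

\begin{proof}
\emph{The energy.} We compare each piece and its adjacent half-necks with the corresponding part of $\Ps$. On the piece and on the collars, the energies differ by $O(e^{-T/2})$. On the rest of a half-neck, $\Lambda$ vanishes to second order at $\eps=0$, $v=0$. Moreover, $v$ differs from the nearer of the two tails $w^\pm$ by $O(e^{-T/2}e^{-d/2}+e^{-D/2})$ in $C^2$. So the energy of the half-neck exceeds that of the end of $\Ps$ by at most $C(e^{-T/2}+\eps^2D)$.

There are fewer than $2N$ necks, and $\sum_j\eps_j^2D_j\le Ce^{-T}NT$. Therefore
\[
E(\Ph_g)\le\big(12\pi^2+Ce^{-T/2}\big)N .
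\]
As $N\le\frac23g+2$, formula \eqref{defW} gives
\[
\W(\Ph_g)\le\big(4\pi^2-4\pi+Ce^{-T/2}\big)g+C\le30\,g .
\]

\emph{The index.} Consider a long neck of the $j$-th pair. By symmetry we may assume that it is the one with slope $+\eps_j$. Let $A$ be the annulus $\{d\ge D_j/4\}$ in this neck. Its length is at least $D_j/3$, and $\varphi$ is affine on it. By \eqref{rate} we have $1/(2K)\le\eps_j\le\eps_0$. By \eqref{sizes} and \eqref{solution},
\begin{equation}\label{middle}
\|v\|_{C^2(A)}\le Ce^{-D_j/8}\le Ce^{-KT/4}\le\eps_j^3 .
\end{equation}
Since $\eps_jD_j=\Theta_j+O(1)$, the annulus $A$ contains at least $\Theta_j/20$ cylinders of length $4/\eps_j$ with disjoint interiors.

Lemma \ref{leminstable} gives, in each of these cylinders, a variation along which the second derivative of $E$ is negative. As $\Ph_g$ is a critical point, this second derivative is twice the value of $D^2\W(\Ph_g)$ on the normal part of the variation field. These normal fields have disjoint supports, so $D^2\W(\Ph_g)$ is negative definite on their span. Summing over the $2K$ long necks and using \eqref{sizes}, we find
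\[
\Ind(\Ph_g)\ge\frac1{10}\sum_{j=1}^K\Theta_j\ge\frac{Te^{-T/2}}{10}\,K^{3/2}.
\]
The number $T$ is fixed and $K\ge g/7$, so the theorem is proved.
\end{proof}

\subsection{Proof of theorem \ref{necks}}

\begin{proof}
We take the annuli $A$ of the preceding proof, for $2\le j\le K$. There are $2(K-1)\ge g/4$ of them. Since $T$ is fixed, $\eps_j$ is comparable to $g^{-1/2}$ and $D_j$ is comparable to $g$.

By \eqref{middle} and the proof of Lemma \ref{lemslow}, the second fundamental form of $A$ in $\R\times S^2$ is $O(\eps_j)$. Its unit normal is $\sigma_3^jR_{\varphi(t)}(0,0,1)+O(\eps_j)$, and in particular the radial component of the normal is $O(\eps_j)$. This gives (i). The variation of $\varphi$ along $A$ is at least $\eps_jD_j/3\ge c\sqrt g$, which gives (ii). Finally, Lemma \ref{lemslow} and \eqref{middle} show that the energy of $A$ is at least $\eps_j^2D_j\ge c$, which gives (iii).
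\end{proof}

\begin{rem}
In these examples the genus is comparable to the energy, and the surfaces are not embedded. The construction does not decide whether \eqref{linear} holds for embedded Willmore surfaces, or with a constant which depends on the genus. It does show that in an inequality $\Ind\le C_g\,\W$, the constant would have to satisfy $C_g\ge c\sqrt g$ for large even $g$.
\end{rem}

\end{document}
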